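\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\dd}{\mathrm d}
\newcommand{\mk}{\mathsf m}
\newcommand{\TF}{\mathrm{TF}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

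\title[Viscous fluids from Einstein's equations]{On the derivation of relativistic
viscous fluids from Einstein's equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the fluid/gravity correspondence for analytic data near a planar black
hole. Data for the vacuum Einstein equations with negative cosmological constant
that vary on a length scale $1/\ep$ along the conformal boundary are shown to have
a development lasting a time of order $1/\ep$. No symmetry is assumed, and the
amplitude is independent of $\ep$. After an exponentially decaying transient, the
boundary stress-energy tensor is that of a relativistic Navier-Stokes fluid with
$\eta/s=1/4\pi$, up to $O(\ep^2)$, and its gradient expansion is asymptotic to all
orders. The tensor converges to a solution of the relativistic Euler equations.
For data in local equilibrium, the causal equations of Bemfica, Disconzi and
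Noronha reproduce it to second order.
\end{abstract}

\maketitle

\section{Introduction.}

Viscosity matters in the quark-gluon plasma and in colliding neutron stars, and
both require a relativistic description. The stress-energy tensor of an ideal
fluid follows from an action, whereas that of a viscous fluid has to be chosen.
Disconzi \cite{Di} identified this as a main obstacle to the theory and asked
which choice is correct. He listed conditions that a candidate should meet, and
proved causality and well-posedness for a tensor of Lichnerowicz in the
incompressible irrotational case.

Much has been learned about such conditions. The classical theories of Eckart and
of Landau and Lifshitz are unstable \cite{HL}, but causal and well-posed theories
are now available, both of first order \cite{BDN,Ko,BDRS,BDN2} and of
Israel-Stewart type \cite{IS,CSBDN}; see \cite{Pa} for a current account. These
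results show that the theories are consistent. To show that one of them is
correct, one has to derive it from a more fundamental dynamics.

It has long been expected that Einstein's equations are themselves such a
dynamics. Damour \cite{Da} observed that horizons behave like viscous membranes.
Policastro, Son and Starinets \cite{PSS} computed the shear viscosity of a planar
anti-de Sitter black hole, or black brane, from linear response. Bhattacharyya,
Hubeny, Minwalla and Rangamani \cite{BHMR} then constructed slowly varying black
branes as formal series in the gradients, and found that the stress-energy tensor
at infinity is that of a nonlinear viscous fluid; see also \cite{BRSSS,HY}, and
\cite{HK,CL} for the relation to causal first-order theories. This is the
\emph{fluid/gravity correspondence}. It has strong numerical support \cite{CY},
but the series is believed to diverge \cite{HJW}, and we know of no proof that it
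describes actual solutions.

Let $\ep$ be the ratio of the thermal length to the length on which the fluid
varies. We ask three things of a proof: (a) the space-time should exist for a time
of order $1/\ep$, which the fluid needs in order to move; (b) fluid behavior should
emerge from data that are not tuned to produce it; (c) the error should be smaller
than the viscous term. This paper meets the three requirements for analytic data.

Fix $n\ge2$ and put $d=n+1$. The fluid will live on $d$-dimensional Minkowski
space, with metric $\mk=\mathrm{diag}(-1,1,\dots,1)$, so that $n=3$ is the physical
case. In $d+1$ dimensions we solve
\begin{equation}
E:=\Ric(g)+d\,g=0 \label{einstein}
\end{equation}
for a metric in ingoing Bondi-Sachs form,
\begin{equation}
g=z^{-2}\Big[-e^{\omega}(A\,\dd v^2+2\,\dd v\,\dd z)
+h_{ij}(\dd y^i-\beta^i\dd v)(\dd y^j-\beta^j\dd v)\Big]. \label{metric}
\end{equation}
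Here $h=e^\Psi$, with $\Psi$ a symmetric traceless matrix. At the conformal
boundary $z=0$ we require
\begin{equation}
\Psi=z^d\psi+\cdots,\quad \beta=z^db+\cdots,\quad A=1-z^da+\cdots,\quad
\omega=O(z^{d+1}), \label{falloff}
\end{equation}
where the dots are $O(z^{d+1})$. The level sets of $z$ then carry the metric
$z^{-2}(\mk+z^d\kappa+\cdots)$. In units with $16\pi G=1$, the boundary
stress-energy tensor \cite{dHSS} is $d$ times the trace-free part of $\kappa$:
\begin{equation}
T^{00}=na,\qquad T^{0i}=d\,b^i,\qquad T^{ij}=a\,\delta^{ij}+d\,\psi^{ij}.
\label{stress}
\end{equation}
We collect the densities of energy and momentum in
$c=(T^{00},T^{01},\dots,T^{0n})$.

The static black brane has $\Psi=\beta=\omega=0$ and $A=f:=1-z^d$. Its horizon is
at $z=1$, and $c=c_*:=(n,0,\dots,0)$. Dilations and boosts produce a family of
branes, labeled by $\theta>0$ and a unit time-like vector $u=(u^0,\mathbf u)$. Their
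entropy density is $s=4\pi\theta^n$, and their stress-energy tensor is that of an
ideal conformal fluid,
\[
T_0^{\mu\nu}=\theta^d(d\,u^\mu u^\nu+\mk^{\mu\nu}).
\]
Near $c_*$, the value of $c$ determines $(\theta,u)$. We write $T_0(c)$ for the
corresponding tensor, and $\Psi_{\rm eq}(c)$ for the function $\Psi$ of the
corresponding brane, which is given explicitly in section \ref{identify}.

The free data on the null hypersurface $v=0$ are $\Psi$ and $c$; there are no
constraints.

\begin{definition}
Let $K\subset\RR^n$ be open, and let $K^\CC$ be the union of the complex polydiscs
of radius $2$ centered at its points. A \emph{data set of size $\delta$} is a pair
$\mathring\Psi(z,x)$, $\mathring c(x)$, holomorphic for $|z|<2$, $x\in K^\CC$, and
real for real arguments, such that $\mathring\Psi$ is symmetric, traceless and
$O(z^d)$, and
\[
|\mathring\Psi|\le\delta,\qquad |\mathring c-c_*|\le\delta .
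\]
It is \emph{in local equilibrium} if $\mathring\Psi=\Psi_{\rm eq}(\mathring c)$.
\end{definition}

We introduce the slow variables $(t,x)=(\ep v,\ep y)$ and write $\nabla$ for
derivatives with respect to them. With $\Delta^{\mu\nu}=\mk^{\mu\nu}+u^\mu u^\nu$,
let $\cP_u$ be the projection of symmetric tensors onto those that are traceless
and orthogonal to $u$. The shear $\sigma$ is $\cP_u$ applied to
$\frac12(\nabla^\mu u^\nu+\nabla^\nu u^\mu)$. We set $\chi=\ep$ for data in local
equilibrium and $\chi=1$ otherwise.

\begin{theorem}\label{main}
There exist $\delta,t_*,\gamma,\ep_0>0$ and $z_1>1$, depending only on $n$, such
that the following holds for every data set of size $\delta$ and every
$0<\ep\le\ep_0$.

\emph{(i)} Equation \eqref{einstein} has a smooth solution of the form
\eqref{metric}, \eqref{falloff} on
\[
\{0\le v\le t_*/\ep,\quad 0<z\le z_1,\quad \ep y\in K\},
\]
with $\Psi=\mathring\Psi(z,\ep y)$ and $c=\mathring c(\ep y)$ at $v=0$. The
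hypersurface $z=z_1$ is space-like and foliated by trapped surfaces. The tensor $T$
is traceless and conserved.

\emph{(ii)} For every $N\ge0$,
\begin{equation}
T=T_0(c)+\sum_{m=1}^N\ep^mT_m[c]+O\big(\ep^{N+1}+\chi e^{-\gamma t/\ep}\big).
\label{expansion}
\end{equation}
Here $T_m[c]$ is a polynomial in the $x$-derivatives of $c$, of total order $m$,
whose coefficients are analytic functions of $c$ independent of $\ep$ and of the
data.

\emph{(iii)} Define $\theta$ and $u$ by $T^\mu_\nu u^\nu=-n\theta^du^\mu$. Then
\begin{equation}
T^{\mu\nu}=\theta^d(d\,u^\mu u^\nu+\mk^{\mu\nu})-2\ep\eta\,\sigma^{\mu\nu}
+O\big(\ep^2+\chi e^{-\gamma t/\ep}\big),\qquad \eta=\frac{s}{4\pi}.
\label{NS}
\end{equation}
The error terms are uniform on $[0,t_*]\times K$, and the same bounds hold for any
fixed number of their $x$-derivatives.
\end{theorem}

The leading terms in \eqref{NS} form the Landau-Lifshitz tensor, which is not
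suitable for an initial value problem. A causal replacement was introduced in
\cite{BDN}. For constants $a_1,a_2>0$ it reads
\begin{equation}
T_B^{\mu\nu}=T_0^{\mu\nu}+\ep\theta^n\Big[a_1\mathcal A\,\big(u^\mu u^\nu
+\tfrac1n\Delta^{\mu\nu}\big)+a_2(u^\mu\mathcal Q^\nu+\mathcal Q^\mu u^\nu)
-2\sigma^{\mu\nu}\Big], \label{BDN}
\end{equation}
where $\mathcal A=n\,u^\mu\nabla_\mu\log\theta+\nabla_\mu u^\mu$ and
$\mathcal Q^\mu=\Delta^{\mu\nu}\nabla_\nu\log\theta+u^\nu\nabla_\nu u^\mu$. For
$n=3$, the equations $\nabla_\mu T_B^{\mu\nu}=0$ are causal if $a_1\ge4$ and
$a_2\ge3a_1/(a_1-1)$ \cite{BDN}. Our second result compares solutions.

\begin{theorem}\label{compare}
Let $K=\RR^n$, and fix the data in Theorem \ref{main}.

\emph{(i)} The relativistic Euler equations $\nabla_\mu T_0^{\mu\nu}=0$ have a smooth
solution $c_E$ on $[0,t_*]$ with initial value $\mathring c$, and
\[
c=c_E+O(\ep),\qquad T=T_0(c_E)+O(\ep+\chi e^{-\gamma t/\ep}).
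\]

\emph{(ii)} Let the data be in local equilibrium, and decrease
$\delta,t_*,\gamma,\ep_0$ in terms of $a_1,a_2$. Then $\nabla_\mu T_B^{\mu\nu}=0$ has
a solution on $[0,t_*]$ for which, at $t=0$, $T_B^{0\mu}=\mathring c^{\,\mu}$ and
$(\theta,u)$ is the state determined by $\mathring c$. It satisfies
\[
T^{0\mu}=T_B^{0\mu}+O(\ep^2),\qquad T=T_B+O(\ep^2+\ep e^{-\gamma t/\ep}).
\]
\end{theorem}

Locally, the restriction on the amplitude disappears.

\begin{corollary}\label{local}
Every real-analytic solution of the conformal relativistic Euler equations with
$\theta>0$ is, near any given point, the limit in slow variables of the boundary
stress-energy tensors of solutions of \eqref{einstein} that are smooth up to a
hypersurface foliated by trapped surfaces.
\end{corollary}

Let us compare these statements with the rigorous literature. Local existence for
\eqref{einstein} with prescribed conformal boundary is due to Friedrich \cite{Fr}
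and to Enciso and Kamran \cite{EK}; it gives no control on times of order $1/\ep$.
Nonlinear stability of the black brane is known in a symmetry class that excludes
dependence on $y$ \cite{DW}. Any analytic, conserved and traceless tensor is
realized by a solution defined near $z=0$ \cite{Ki}, so a constitutive relation
can only come from regularity at the horizon. In spirit, the closest result is
Nishida's derivation of the compressible Euler equations from the Boltzmann
equation \cite{Ni}, which also concerns small analytic data on a fixed macroscopic
time interval.

As in \cite{Ni}, we treat the spatial derivatives as a perturbation of a relaxation
process. Here, however, the equations are quasi-linear, singular at $z=0$, and of
second order in $y$. We therefore make $z$ complex as well. On a suitable domain,
the red-shift lets the linearized evolution gain a full derivative, and the
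singular terms become a perturbation. We also let the radius of analyticity in $x$
decrease with both $v$ and $|z|$, so that each integration in either variable pays
for one derivative in $y$. The whole time interval is then reached by a single
contraction. Sums of weighted suprema were used in this way by Duchon and Robert
\cite{DR}. The use of the red-shift to obtain a discrete spectrum is familiar from
the theory of quasinormal modes \cite{Wa}, and we exclude growing modes with an
identity of Horowitz and Hubeny \cite{HH}.

The hypotheses deserve some comments. Analyticity is essential to the proof, and
Bondi-like gauges are in general only weakly hyperbolic \cite{GHZ}. Uniqueness is
obtained only in the analytic class in which the solution is constructed. The time
$t_*$ need not be the full lifespan of the Euler flow. Finally, the fluid is
conformal and moves on a flat background; gravity lives in one more dimension.

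In section \ref{system} we put \eqref{einstein} in integral form. Section
\ref{linear} studies the characteristics and the linear problem. Theorem
\ref{main} is proved in section \ref{proof}, and Theorem \ref{compare} and Corollary
\ref{local} in section \ref{comparison}. Elementary estimates for holomorphic
functions are collected in appendix \ref{spaces}.

\medskip
\noindent\textbf{Convention.} The indices $\mu,\nu$ run from $0$ to $n$, and $i,j,k$
from $1$ to $n$. We write $\pa_i=\pa/\pa y^i=\ep\nabla_i$, and $\nabla^\alpha$ is a
derivative in $x$ with multi-index $\alpha$. Constants in $\lesssim$ do not depend
on $\ep$, on the data, or on the parameters $\rho$ and $\lambda$ introduced below.

\section{The system of equations.}\label{system}

\subsection{The main equations.}
Let $D$ be the connection of $h$ at fixed $(v,z)$, let $\dv\beta=\pa_i\beta^i$, and
put
\[
P=h^{-1}h_z,\qquad Q=h^{-1}(h_v+\cL_\beta h),
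\]
where $\cL_\beta$ is the Lie derivative. Since $\det h=1$, we have $\tr P=0$ and
$\tr Q=2\dv\beta$.

Set $\varphi=\omega-2\log z$. The null normal $\pa_z$ of $\{v=\text{const}\}$ has
inaffinity $\varphi_z$, shape operator $W=\frac12P-I/z$, and rotation form
$\varpi_i=\frac12(\pa_i\omega+e^{-\omega}h_{ij}\beta^j_z)$. The Raychaudhuri and
Codazzi equations (see \cite{GJ}) read
\begin{align*}
\Ric_{zz}&=\varphi_z\tr W-\pa_z\tr W-\tr W^2,\\
\Ric_{zi}&=(\pa_z+\tr W)\varpi_i+D_jW^j_i-\pa_i(\varphi_z+\tr W).
\end{align*}
For the tangential components, let $q=-e^\varphi(A\,\dd v^2+2\,\dd v\,\dd z)$,
$\hat h=z^{-2}h$, $\mathcal D_z=\pa_z$ and $\mathcal D_v=\pa_v+\cL_\beta$. The
Kaluza-Klein decomposition gives
\begin{align*}
\hat h^{-1}\Ric={}&\hat h^{-1}\big(\Ric(h)-D^2\omega-\tfrac12D\omega\otimes D\omega
-\tfrac12e^{-2\varphi}\,\hat h\beta_z\otimes\hat h\beta_z\big)\\
&-\tfrac12|g|^{-1/2}\mathcal D_a\big(|g|^{1/2}q^{ab}\,\hat h^{-1}\mathcal D_b\hat h\big),
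\end{align*}
where $a,b\in\{v,z\}$ and $\cL_\beta$ acts on $|g|^{1/2}=z^{-n-2}e^\omega$ as on a
density. Thus $E_{zz}=0$, $E_{zi}=0$ and $E_{ij}=0$ become
\begin{gather}
\omega_z=-\frac{z}{4n}\tr P^2, \label{M1}\\
\Big(\pa_z-\frac nz\Big)\big(e^{-\omega}h_{ij}\beta^j_z\big)
=\pa_i\omega_z+\frac nz\pa_i\omega-D_jP^j_i, \label{M2}
\end{gather}
and $\cE=0$, where $\cE$ is the $h$-self-adjoint matrix
\begin{equation}
\begin{split}
\cE={}&\Big(\pa_z-\frac nz\Big)(Q-AP)+(\pa_v+\cL_\beta+\dv\beta)P
-e^{-\omega}\beta_z\otimes h\beta_z\\
&+2e^\omega h^{-1}\big(\Ric(h)-D^2\omega-\tfrac12D\omega\otimes D\omega\big)
+\frac2z\Big(A_z-\frac dz(A-e^\omega)-\dv\beta\Big)I .
\end{split}\label{M3}
\end{equation}
We call these the main equations. For $n=2$ they are the classical equations of
Bondi and Sachs \cite{MW} with a cosmological constant; a similar hierarchy is used
numerically in \cite{CY}. The next lemma is the usual Bondi-Sachs argument.

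\begin{lemma}\label{bianchi}
A metric \eqref{metric} whose coefficients are smooth up to $z=0$, and which
satisfies \eqref{falloff}, the main equations and $\pa_\mu T^{\mu\nu}=0$, solves
\eqref{einstein}. The same is true for the linearized equations at a solution.
\end{lemma}

\begin{proof}
With indices running over all $d+1$ coordinates, the Bianchi identity is
\[
|g|^{-1/2}\pa_a\big(|g|^{1/2}E^a_b\big)+\tfrac12E_{ac}\,\pa_bg^{ac}
-\tfrac12\pa_b\tr E=0 .
\]
We have $g^{vv}=g^{vi}=0$ and $g^{vz}=-e^{-\varphi}$. For $b=z$ the identity reduces
to $nz^{-1}e^{-\varphi}E_{vz}=0$. For $b=i$ it then gives $\pa_z(z^{-n}E_{vi})=0$.
Once $E_{vi}=0$, the case $b=v$ gives $\pa_z(z^{-n}E_{vv})=0$.

It remains to find the limits at $z=0$. Since $g^{zz}=z^2(1-az^d+\cdots)$, the shape
operator of a level set of $z$ is
\[
-\delta^\mu_\nu+\tfrac12z^d(a\,\delta^\mu_\nu+d\,\kappa^\mu_\nu)+\cdots
=-\delta^\mu_\nu+\tfrac12z^dT^\mu_\nu+O(z^{d+1}).
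\]
The $v$-component of its unit normal is $-z+O(z^2)$. The Codazzi equation gives
$z^{-n}E_{v\nu}\to-\frac12\pa_\mu T^\mu_\nu=0$, first for $\nu=i$ and then for
$\nu=0$. The Bianchi identity is linear in $E$, so the argument can be
differentiated at a solution.
\end{proof}

\subsection{Integral form.}
If $w=O(z^m)$ and $0\le p<m+1$, then
\[
V_pw(z)=z\int_0^1s^{-p}w(sz)\,\dd s
\]
is the solution of $(\pa_z-p/z)V_pw=w$ that is $O(z^{m+1})$. The linearization of the
trace-free part $\cE^\TF$ at the static brane, for perturbations independent of
$y$, is
\begin{equation}
\Box\Psi:=\Big(2\pa_z-\frac nz\Big)\Psi_v-\Big(\pa_z-\frac nz\Big)(f\Psi_z)
=\Big(2\pa_z-\frac nz\Big)(\Psi_v-L\Psi), \label{box}
\end{equation}
where
\[
L\Psi=\tfrac12f\Psi_z-\tfrac12V_{n/2}\Big(\frac{n}{2z}f\Psi_z\Big).
\]
The terms of order $z^n$ cancel in $L\Psi$, so $L$ preserves the condition
$\Psi=O(z^d)$.

Put $B=A-f$. The main equations and the conservation law are equivalent to
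\begin{equation}
\begin{gathered}
\omega=V_0N_1,\qquad \beta=z^db+V_0V_nN_2,\qquad B=z^d(1-a)+V_dN_3,\\
\Psi_v=L\Psi+\tfrac12V_{n/2}N_4,\qquad c^\nu_v=-\pa_jT^{j\nu},
\end{gathered}\label{integral}
\end{equation}
with $a$, $b$ and $T$ expressed through $c$ and $\psi$ by \eqref{stress}, and
\begin{align*}
N_1&=-\frac z{4n}\tr P^2,\\
(N_2)_i&=\Big(\pa_z-\frac nz\Big)\big((I-e^{-\omega}h)\beta_z\big)_i
+\pa_i\omega_z+\frac nz\pa_i\omega-D_jP^j_i,\\
N_3&=-\frac dz(e^\omega-1)+2\dv\beta\\
&\quad-\frac zn\Big[\dv\beta_z+e^\omega\big(R(h)-\Delta_h\omega
-\tfrac12|D\omega|_h^2\big)-\tfrac12e^{-\omega}|\beta_z|_h^2\Big],\\
N_4&=\Box\Psi-h^{1/2}\cE^\TF h^{-1/2}.
\end{align*}
The equation for $B$ is the trace of \eqref{M3}, and $N_4$ is symmetric and
traceless. We shall use only the following properties, which can be read off from
these formulas.

\smallskip
(S1) If $\Psi,\beta,B=O(z^d)$ and $\omega=O(z^{d+1})$, then $N_1=O(z^{2n+1})$,
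$N_2=O(z^n)$, $N_3=O(z^d)$ and $N_4=O(z^n)$. Hence the right-hand sides of
\eqref{integral} are defined and respect \eqref{falloff}.

(S2) Assign level $2$ to $\Psi,\omega,\beta$ and level $1$ to $\Psi_v,B$. Let $\pa_z$,
$\pa_i$, and division by $z$ of a function vanishing at $z=0$, each lower the level
by one. Give a product the lowest level of its factors. Then $N_1$ has level $1$,
the other $N_l$ have level at least $0$, and no product contains two factors of
level $0$.

(S3) Every linear term in the $N_l$ contains a derivative $\pa_i$, except for
$-d\omega/z$ in $N_3$.

\section{Characteristics and the linear problem.}\label{linear}

\subsection{Characteristics.}
The characteristics of $\Box$ are the lines $v=\text{const}$ and the outgoing rays
$\dd z/\dd v=-f/2$. Followed to the past, the latter are given by the flow $Z_s$ of
the vector field $f/2$, for which the horizon is a sink. We use this flow on the
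triangle
\[
\Omega=\{z\in\CC:\ |\im z|<\varkappa(\re z+\varkappa),\ \re z<1+\varkappa\},
\]
which contains $[0,1]$. On its slanted sides,
\[
\varkappa\re f\mp\im f=\varkappa\big(1+n(\re z)^d+O(\varkappa)\big),
\]
and on its vertical side, $\re f=-d\varkappa+O(\varkappa^2)$. We fix $\varkappa>0$ so
small that $f$ points strictly inward on all three sides and $|z|<2$ on
$\overline\Omega$. If $\ell(z)$ is the distance to $\pa\Omega$, it follows that
$Z_s(\Omega)\subset\Omega$ for $s\ge0$, and
\begin{equation}
\begin{gathered}
\ell(Z_s(z))\gtrsim\ell(z)+\min(s,1),\qquad |Z_s(z)|\le|z|+Cs,\\
|\pa_zZ_s|+|\pa_z^2Z_s|\lesssim e^{Cs}.
\end{gathered}\label{flow}
\end{equation}

For $w$ holomorphic on $\Omega$, $\rho\ge0$ and $j=0,1,2$, define
\begin{equation}
|w|_{j,\rho}=\sum_{l=0}^j(1+\rho)^{j-l}\sup_{z\in\Omega}\
\ell(z)^{1/2}e^{-\rho|z|}\,|\pa_z^lw(z)|. \label{norm}
\end{equation}
By Lemma \ref{calculus}, the index $j$ behaves as the level in (S2), uniformly in
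$\rho$, and $V_p$ raises it by one. We write $|w|_j=|w|_{j,0}$, and let $Y^j$ be the
space of symmetric traceless $\Psi=O(z^d)$ with $|\Psi|_j<\infty$. Functions of $v$
are understood to be jointly continuous in $(v,z)$, and integrals in $v$ are taken
at fixed $z$.

\subsection{The linear estimate.}

\begin{proposition}\label{maxreg}
There exist $\Lambda\ge1$ and $\gamma>0$ with the following property. Let either
$\rho\ge0$ and $\tau=\Lambda\rho$, or $\rho=0$ and $\tau=-\gamma$. Given
$\Psi(0)\in Y^2$ and $G$ locally bounded with values in $Y^1$, the equation
$\Psi_v=L\Psi+G$ has a unique solution locally bounded in $Y^2$, and on any interval
$[0,v_0]$,
\begin{equation}
\sup_ve^{-\tau v}\big(|\Psi|_{2,\rho}+|\Psi_v|_{1,\rho}\big)
\lesssim|\Psi(0)|_{2,\rho}+\sup_ve^{-\tau v}|G|_{1,\rho}, \label{MR}
\end{equation}
with a constant independent of $v_0$. Moreover, $L:Y^2\to Y^1$ is an isomorphism.
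\end{proposition}

\begin{proof}
Write $[w]_j=\sup_ve^{-\tau v}|w|_{j,\rho}$. By Lemma \ref{calculus},
$|L\Psi|_{1,\rho}\lesssim|\Psi|_{2,\rho}$, so it is enough to estimate $[\Psi]_2$.

\emph{Step 1: transport.} The solution of $w_v=\frac12fw_z+G$ is
\[
w(v)=w(0)\circ Z_v+\mathcal TG,\qquad
\mathcal TG(v)=\int_0^vG(v-s)\circ Z_s\,\dd s .
\]
By \eqref{flow}, composition with $Z_s$ has norm $\lesssim e^{C_0(1+\rho)s}$ for
$|\cdot|_{j,\rho}$, with some $C_0\ge1$. If $\tau\ge2C_0(1+\rho)$, then
\begin{equation}
\tau[\mathcal TG]_1+[\mathcal TG]_2\lesssim[G]_1. \label{transport}
\end{equation}
Only the second derivative in $z$ needs an argument. By Lemma \ref{calculus}(e), it
is controlled through
\[
\int_0^\infty e^{-\tau s/2}\Big(1+\rho+\frac1{\ell(Z_s(z))}\Big)
\ell(Z_s(z))^{-1/2}\,\dd s\lesssim\ell(z)^{-1/2},
\]
which follows from the first inequality in \eqref{flow}.

\emph{Step 2: large $\tau$.} For any holomorphic $w$, let $\tilde w$ be $w$ minus its
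Taylor polynomial of degree $n$ at $0$, and put
\[
\cK w=\tfrac12V_{n/2}\Big(\frac n{2z}f\tilde w_z\Big).
\]
Lemma \ref{calculus}(b)--(d) gives $|\cK w|_{1,\rho}\lesssim(1+\rho)|w|_{1,\rho}$.
Hence, if $\Lambda$ is large and $\tau\ge\Lambda(1+\rho)/2$, the equation
\begin{equation}
w(v)=w(0)\circ Z_v+\mathcal T(G-\cK w) \label{duhamel}
\end{equation}
is uniquely solved by a Neumann series in $[\,\cdot\,]_1$, and \eqref{transport}
yields $[w]_2\lesssim|w(0)|_{2,\rho}+[G]_1$. The Taylor coefficients $w_m$ at $z=0$
satisfy $\pa_vw_m=\frac12(m+1)w_{m+1}$ for $m<n$, and $\pa_vw_n=0$. They therefore
vanish for $m\le n$, and $w$ solves $w_v=Lw+G$. This proves \eqref{MR} for
$\tau\ge\Lambda(1+\rho)/2$, and in particular for $\rho\ge1$, $\tau=\Lambda\rho$.

\emph{Step 3: decay.} Take $\rho=0$ and $G=0$. Equation \eqref{duhamel} defines a
semigroup $S(v)$ on $Y^1$. Since $Z_1(\Omega)$ is relatively compact in $\Omega$,
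\eqref{transport} shows that $S(1)$ maps $Y^1$ boundedly into $Y^2$. The inclusion
$Y^2\subset Y^1$ is compact, by Montel's theorem and because first derivatives of
elements of $Y^2$ are bounded. So $S(1)$ is compact.

Suppose its spectral radius is at least $1$. It then has a finite-dimensional
eigenspace, invariant under $S(v)$, for an eigenvalue of modulus at least $1$. This
space contains a mode $L\phi=\varsigma\phi$ with $\re\varsigma\ge0$. By \eqref{box},
a nonzero entry of $\phi$, again denoted by $\phi$, satisfies
\begin{equation}
\varsigma\,(2\phi'-n\phi/z)=z^n(z^{-n}f\phi')'. \label{mode}
\end{equation}
Following \cite{HH}, we multiply by $z^{-n}\bar\phi$ and integrate over $[0,1]$:
\[
\varsigma\int_0^1z^{-n}(2\phi'-n\phi/z)\bar\phi\,\dd z=-I_0,\qquad
I_0=\int_0^1z^{-n}f|\phi'|^2\,\dd z>0 .
\]
Thus $\varsigma\ne0$. The real part of the first integral is $|\phi(1)|^2$, so
$|\phi(1)|^2=-I_0\re(1/\varsigma)\le0$. Hence $\phi$ vanishes at $z=1$, to some order
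$m\ge1$. The leading term of \eqref{mode} at $z=1$ then gives $2\varsigma=-dm$, a
contradiction. We conclude that $\|S(v)\|\lesssim e^{-2\gamma v}$ on $Y^1$ for some
$\gamma>0$.

\emph{Step 4: $\rho\le1$.} These norms are equivalent to those with $\rho=0$, which we
now use. For $\tau\ge-\gamma$, Duhamel's formula gives
$[\Psi]_1\lesssim|\Psi(0)|_1+[G]_1$. With $M=\Lambda+\gamma$, the function
$e^{Mv}\Psi$ solves the equation with source $e^{Mv}(G+M\Psi)$. Step 2, with $\tau+M$
in place of $\tau$, gives \eqref{MR}.

Finally, $L$ is injective by Step 3. If $G\in Y^1$, then $\int_0^vS(s)G\,\dd s$ is
bounded in $Y^2$ by \eqref{MR} and converges in $Y^1$ as $v\to\infty$. Its limit
$\phi\in Y^2$ solves $L\phi=-G$.
\end{proof}

\section{Proof of Theorem \ref{main}.}\label{proof}

\subsection{Existence.}\label{existence}
Let $\lambda\ge1$ be a large constant, and put
\[
t_*=\frac1{\Lambda\lambda},\qquad \ep_0=\frac1\lambda,\qquad
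\rho_\alpha=\lambda\ep|\alpha|.
\]
We regard the unknowns as functions of $v\in[0,t_*/\ep]$, $z\in\Omega$ and $x\in K$.
For such a function $w$, and for a function $\phi$ independent of $z$, define
\begin{align*}
\|w\|_j&=\sum_\alpha\frac1{\alpha!}\sup_{v,x}\ e^{-\Lambda\rho_\alpha v}\,
|\nabla^\alpha w|_{j,\rho_\alpha},\\
\|\phi\|_{\pa}&=\sum_\alpha\frac{(1+\rho_\alpha)^{2-d}}{\alpha!}\sup_{v,x}\
e^{-\Lambda\rho_\alpha v}\,|\nabla^\alpha\phi| .
\end{align*}
Since $\rho_\alpha$ is additive in $\alpha$, the Leibniz rule and Lemma
\ref{calculus} give
\[
\|w\tilde w\|_j\lesssim\|w\|_{\max(j,1)}\|\tilde w\|_j .
\]
Also, $\pa_z$ and division by $z$ lose one level, $V_p$ gains one, and
\begin{equation}
\|z^d\phi\|_2\lesssim\|\phi\|_\pa,\qquad \|\psi\|_\pa\lesssim\|\Psi\|_2 .
\label{trace}
\end{equation}
Applying Proposition \ref{maxreg} to each $\nabla^\alpha\Psi$, we find for
$\Psi_v=L\Psi+G$ that
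\begin{equation}
\|\Psi\|_2+\|\Psi_v\|_1\lesssim\|\Psi(0)\|_2+\|G\|_1 , \label{linglobal}
\end{equation}
where $\Psi(0)$ is regarded as constant in $v$.

Derivatives in $y$ are small:
\begin{equation}
\|\pa_iw\|_j\lesssim\lambda^{-1}\|w\|_{j+1},\qquad
\Big\|\int_0^v\pa_i\phi\,\dd v'\Big\|_\pa\lesssim\lambda^{-1}\|\phi\|_\pa .
\label{small}
\end{equation}
To see this, let $\alpha'=\alpha+e_i$. Then
\[
\frac{\nabla^\alpha\pa_iw}{\alpha!}=\ep(\alpha_i+1)\frac{\nabla^{\alpha'}w}{\alpha'!},
\qquad \ep(\alpha_i+1)\le\frac{\rho_{\alpha'}}\lambda .
\]
The weights attached to $\alpha$ and $\alpha'$ are comparable, because
$\lambda\ep\le1$, $\Lambda\lambda\ep v\le1$ and $|z|<2$. This gives the first
inequality. For the second, use also
$\int_0^ve^{\Lambda\rho_{\alpha'}v'}\dd v'\le
e^{\Lambda\rho_{\alpha'}v}/(\Lambda\rho_{\alpha'})$.

Consider the Banach space of $U=(\Psi,\omega,\beta,B,c-c_*)$, vanishing at $z=0$ as in
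(S1), with norm
\[
\|U\|=\|\Psi\|_2+\|\Psi_v\|_1+\|\omega\|_2+\|\beta\|_2+\|B\|_1+\|c-c_*\|_\pa .
\]
We turn \eqref{integral} into a fixed point equation $U=\mathcal M(U)$ by solving its
last two equations with initial values $\mathring\Psi$ and $\mathring c$. In the
three linear terms $z^db$, $z^d(1-a)$ and $-d\omega/z$, we replace $c$ and $\omega$
by the right-hand sides of their own equations. This does not change the fixed
points.

By Cauchy's estimates and $\rho_\alpha\le|\alpha|$, we have
$\|\mathring\Psi\|_2+\|\mathring c-c_*\|_\pa\lesssim\delta$. By (S1), (S2) and the
estimates above, $\mathcal M$ is a convergent power series on a ball whose radius
does not depend on $\lambda$ or $\ep$, with uniform bounds. By (S3), \eqref{trace}
and \eqref{small}, its linear part has norm $\lesssim1/\lambda$. Hence, on that ball,
\[
\|\mathcal M(0)\|\lesssim\delta,\qquad
\|\mathcal M(U)-\mathcal M(\tilde U)\|\lesssim
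\big(\lambda^{-1}+\|U\|+\|\tilde U\|\big)\|U-\tilde U\| .
\]
We fix $\lambda$ large, and then take $\delta$ small. There is a unique small fixed
point. It satisfies $\|U\|\lesssim\delta$, and it is real for real $z$ by uniqueness.
In particular,
\begin{equation}
|\nabla^\alpha\Psi|_2+|\nabla^\alpha(c-c_*)|\le\delta\,C^{|\alpha|+1}\alpha!
\qquad\text{on }[0,t_*/\ep]\times K . \label{bounds}
\end{equation}

The solution is smooth in $v$. Indeed, suppose that $\Psi$, $c$ and their
$x$-derivatives are $C^m$ in $v$, locally uniformly in $z\in\Omega$. Then so are
$\omega$, $\beta$ and $A$, which are obtained by quadratures from \eqref{M1},
\eqref{M2} and the trace of \eqref{M3}. So is $c_v$. For $Q_0=h^{-1}h_v$ we have
$P_v=\pa_zQ_0+[P,Q_0]$, and \eqref{M3} takes the form
\[
(2\pa_z-n/z)Q_0+[P,Q_0]=\text{terms already known to be }C^m .
\]
After applying $V_{n/2}$ this is a linear Volterra equation, so $Q_0$ is $C^m$ and
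$\Psi$ is $C^{m+1}$.

By Lemma \ref{bianchi}, $g$ solves \eqref{einstein}. Let $z_1=1+\varkappa/2$. At
$z=z_1$ we have $A=f(z_1)+O(\delta)<0$, so this hypersurface is space-like. The
expansions of its sections $v=\text{const}$ along the future null normals $\pa_z$ and
$\pa_v-\frac12A\pa_z+\beta^i\pa_i$ are $-n/z$ and $nA/2z+\dv\beta$. Both are negative.
This proves (i).

\subsection{The gradient expansion.}\label{gradient}
We now fix $x$ and eliminate $\omega$, $\beta$ and $A$. Let
\[
J=(\Psi,\,c,\,\ep\nabla\Psi,\,\ep\nabla c,\,\ep^2\nabla^2\Psi),\qquad
J_*=(0,c_*,0,0,0),
\]
with $\nabla=\nabla_x$ and with the derivatives of $\Psi$ measured in $Y^2$. The
quadratures just described express $\omega$, $\pa_i\omega$, $\pa_i\pa_j\omega$,
$\beta$, $\pa_i\beta$ and $A$ as holomorphic functions of $J$. The term $N_4$ is affine
in $\Psi_v$, with a coefficient that vanishes at $J_*$, so we can solve for $\Psi_v$.
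The result is a system
\begin{equation}
\Psi_v=\cG(J),\qquad c_v=-\ep\nabla_j\cF^j(J), \label{abstract}
\end{equation}
where $\cF^j=(T^{j\nu})_\nu$. The maps $\cF^j$ and $\cG$, the latter with values in
$Y^1$, are holomorphic near $J_*$ and independent of $\ep$. Moreover, $\cG(J_*)=0$ and
$D_\Psi\cG(J_*)=L$.

The next lemma is a Chapman-Enskog expansion. It uses only the properties just
listed and the case $\rho=0$ of Proposition \ref{maxreg}. Put
$R_N=\ep^{N+1}+\chi e^{-\gamma v}$.

\begin{lemma}\label{slow}
There are $Y^2$-valued polynomials $\Phi_m[c]$ in the $x$-derivatives of $c$, of total
order $m$ and with coefficients holomorphic near $c_*$, such that the following
holds. Let a solution of \eqref{abstract} satisfy \eqref{bounds} with $\delta$ small.
Let $\chi=1$, or let $\chi=\ep$ and $\Psi=\Phi_0(c)$ at $v=0$. Then
$w=\Psi-\sum_{m\le N}\ep^m\Phi_m[c]$ satisfies
\[
|\nabla^\alpha w|_2+|\nabla^\alpha w_v|_1\le C_{N,\alpha}R_N .
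\]
\end{lemma}

\begin{proof}
The implicit function theorem gives a unique small solution $\Phi_0(c)$ of
$\cG(\Phi_0,c,0,0,0)=0$. The derivative $L_c=D_\Psi\cG$ at this point is invertible.
For $\Phi=\sum_m\ep^m\Phi_m[c]$, consider the formal equation
\begin{equation}
\cG(J[\Phi,c])=-D\Phi[c]\big(\ep\nabla_j\cF^j(J[\Phi,c])\big), \label{invariance}
\end{equation}
where $D\Phi[c]$ is the linearization of $c\mapsto\Phi[c]$. At order $\ep^m$ it
expresses $L_c\Phi_m$ through $\Phi_0,\dots,\Phi_{m-1}$, and so determines $\Phi_m$.

Now truncate $\Phi$ at order $N$. We may assume that $\ep$ is small in terms of $N$,
since otherwise the claim follows from \eqref{bounds}. Then \eqref{invariance} holds
up to $O(\ep^{N+1})$, with all $x$-derivatives. Subtracting it from \eqref{abstract}
gives
\[
w_v=Lw+\mathcal N_0w+\ep\sum_{|\alpha'|\le N+3}\mathcal N_{1,\alpha'}\nabla^{\alpha'}w
+O(\ep^{N+1}).
\]
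The coefficients are bounded operators from $Y^2$ to $Y^1$, as are all their
$x$-derivatives, and $\|\mathcal N_0\|\le C\delta$ with $C$ independent of $N$.

Estimate \eqref{MR} holds with the weights $e^{-\gamma v}$ and $1$. By splitting the
source, it also holds with the weight $R_N$. Put
\[
W_k=\max_{|\alpha|\le k}\ \sup_{v,x}\ |\nabla^\alpha w|_2/R_N .
\]
At $v=0$, all $x$-derivatives of $w$ are $O(\chi)$. We differentiate the equation,
absorb the term $\mathcal N_0\nabla^\alpha w$, and argue by induction on $|\alpha|$.
This gives
\[
W_k\le C_{N,k}(1+\ep W_{k+N+3}).
\]
By \eqref{bounds}, $W_k\le C_{N,k}\ep^{-N-1}$ for every $k$. Iterating $N+1$ times
bounds $W_k$ uniformly in $\ep$. The equation then bounds $w_v$.
\end{proof}

The coefficient $\psi$ is a bounded linear functional of $\Psi\in Y^1$. Inserting the
lemma in \eqref{stress} gives an expansion of the form \eqref{expansion}, in which
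$T_m$ is traceless and $T_m^{0\nu}=0$ for $m\ge1$. The $v$-derivative of the remainder
is also $O(R_N)$. It remains to identify the first two terms.

\subsection{The pressure and the viscosity.}\label{identify}
The tensor $T$ transforms covariantly under Poincar\'e transformations and
dilations. It is unchanged if $(v,y)$ is modified by $O(z^{d+1})$ and $z$ by a factor
$1+O(z^d)$, since $\kappa$ then changes by a multiple of $\mk$.

In Kerr-Schild form, the brane with parameters $(\theta,u)$ is
\[
\zeta^{-2}\big[\mk_{\mu\nu}\dd X^\mu\dd X^\nu+\dd\zeta^2
+H(u_\mu\dd X^\mu+\dd\zeta)^2\big],\qquad H=(\theta\zeta)^d .
\]
Put $v=X^0-\zeta+\xi^0(\zeta)$ and $y^i=X^i+\xi^i(\zeta)$, with $\xi(0)=0$. Denoting
$\dd\xi/\dd\zeta$ by $\dot\xi$, the conditions $g^{vv}=g^{vi}=0$ read
\[
\dot\xi^0(\dot\xi^0-2)=H(u^0-1+\dot\xi^0)^2,\qquad
(\dot\xi^0-1)\dot\xi^i=H(u^0-1+\dot\xi^0)(u^i+\dot\xi^i).
\]
For $c$ near $c_*$ they have a small solution $\dot\xi=O(\zeta^d)$, holomorphic for
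$|\zeta|<3$. The metric then has the form \eqref{metric}, \eqref{falloff}, with
\[
z=\zeta\,(1+H|\mathbf u|^2)^{-1/2n},\qquad
e^{\Psi_{\rm eq}}=(1+H|\mathbf u|^2)^{-1/n}(I+H\,\mathbf u\otimes\mathbf u).
\]
Its stress-energy tensor is $T_0$. Since it is a small solution independent of $v$
and $y$, we have $\Phi_0=\Psi_{\rm eq}$. This completes the proof of (ii). Note that
$\Psi_{\rm eq}=O(|\mathbf u|^2)$ for $|z|<2$, so data in local equilibrium exist for
every $\mathring c$ of size $\delta$.

The viscosity comes from the following linear computation, which is essentially that
of \cite{BHMR} in a different gauge.

\begin{lemma}\label{viscosity}
Let $k$ solve the linearized Einstein equations at the static brane. Suppose that
$z^2k$ is smooth for $0\le z\le1$, is $O(z^d)$, and is affine in $(v,y)$. Then its
linearized stress-energy tensor $\dot T$ satisfies
\[
(\dot T^{ij})^\TF=-(\pa_ib^j+\pa_jb^i)^\TF,\qquad b^i=\dot T^{0i}/d .
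\]
\end{lemma}

\begin{proof}
For a vector field $\xi$, the components $z^2(\cL_\xi g)_{zz}$, $z^2(\cL_\xi g)_{zi}$
and $z^2\delta^{ij}(\cL_\xi g)_{ij}$ are
\[
-2\pa_z\xi^v,\qquad \pa_z\xi^i-\pa_i\xi^v,\qquad 2\pa_i\xi^i-2n\xi^z/z .
\]
Solving for $\xi^v,\xi^i,\xi^z$ in this order, we put $k$ in the linearized gauge
\eqref{metric}. The field $\xi$ is $O(z^{d+1})$ and affine in $(v,y)$, so the
hypotheses and $\dot T$ are preserved.

The linearization of \eqref{M1} gives $\omega=0$. That of $\cE^\TF=0$ is then
\[
\Box\Psi+(\pa_z-n/z)\Sigma=0,\qquad \Sigma=(\pa_i\beta^j+\pa_j\beta^i)^\TF .
\]
A derivative $\phi$ of $\Psi$ in $v$ or $y$ depends only on $z$ and solves
$(z^{-n}f\phi')'=0$. Since $f(1)=0$ and $\phi(0)=0$, it vanishes. So $\Psi=\Psi(z)$,
and \eqref{M2} gives $\beta=z^db$. Writing $\Sigma=z^d\Sigma_0$, we see that
$z\Sigma_0-z^{-n}f\Psi'$ is constant. Its values at $z=1$ and $z=0$ are $\Sigma_0$ and
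$-d\,\psi$. Hence $d\,\psi=-\Sigma_0$.
\end{proof}

Fix a real $c_0$ near $c_*$ and vectors $p_1,\dots,p_n$. Let $p_0$ be the time
derivative that the Euler equations assign to the state $c_0$ with spatial gradient
$p$. For a small parameter $r$, put
\[
c=c_0+r(p_0v+p_jy^j),\qquad \Psi=\Phi_0(c)+r\,\Phi_1(c_0;p),
\]
and determine $\omega,\beta,A$ by quadratures. By \eqref{invariance}, the main
equations and the conservation law hold up to $O(r^2)$ on bounded sets. By Lemma
\ref{bianchi}, the derivative $k$ of the metric at $r=0$ solves the linearized
Einstein equations at the brane $c_0$. It is affine in $(v,y)$, and
\[
\dot T=DT_0(c_0)(p_0v+p_jy^j)+T_1(c_0;p).
\]

Undo the above change of coordinates, and apply the boost and dilation that make
this brane the static one. These maps are affine in $(v,y)$ at fixed $z$, and the
horizon lies in $z<z_1$ if $c_0$ is close to $c_*$. So Lemma \ref{viscosity} applies.
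The projection $\cP_u$ annihilates variations of $T_0$, and $T_1(c_0;p)$ is constant.
Restoring the scale, we obtain
\begin{equation}
\cP_uT_1[c]=-2\theta^n\sigma_E[c]. \label{T1}
\end{equation}
Here $(\theta,u)$ is the state determined by $c$, and $\sigma_E[c]$ is its shear, with
time derivatives eliminated by the Euler equations.

Every traceless tensor near $T_0(c_*)$ can be written uniquely as
$T_0(\theta,u)+\Pi$ with $\Pi=\cP_u\Pi$ and $(\theta,u)$ as in (iii). The decomposition
is analytic, and the differential of $T\mapsto\Pi$ at an ideal tensor is $\cP_u$. By
\eqref{expansion} with $N=1$ and \eqref{T1},
\[
\Pi=-2\ep\theta^n\sigma_E[c]+O(R_1).
\]
The difference $T-T_0(c)$ is $O(\ep+R_1)$, and its derivatives in $v$ and $y$ are
$O(R_1)$. The same is therefore true of the difference between the velocity in (iii)
and the one determined by $c$. Also, $c_v$ differs from its Euler value by $O(R_1)$.
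Hence $\ep\sigma=\ep\sigma_E[c]+O(R_1)$. Since $\theta^n=s/4\pi$, this proves
\eqref{NS} and Theorem \ref{main}. \qed

\section{Comparison with the inviscid and the causal equations.}\label{comparison}

Let $F_m^j=(T_m^{j\nu})_\nu$. By \eqref{expansion}, the conservation law reads
\begin{equation}
c_t+\nabla_jF_0^j(c)=-\ep\nabla_jF_1^j[c]+O(\ep^2+\chi e^{-\gamma t/\ep}).
\label{conservation}
\end{equation}
Near $c_*$ the Euler system on the left is symmetrizable hyperbolic, with speeds less
than $1$. We use its standard energy estimate in a truncated light cone. Suppose that
two functions near $c_*$, bounded in $C^{k+1}_x$ together with their first time
derivatives, have the same initial values and solve the system with sources $S$ and
$\tilde S$. Then their difference is bounded in $H^k$ on each section of the cone by
$C\int\|S-\tilde S\|_{H^k}\,\dd t$.

\begin{proof}[Proof of Theorem \ref{compare}]
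By \eqref{bounds} and the conservation law, $c$ and $c_t$ are bounded with all their
$x$-derivatives. Along a subsequence, $c$ converges to a smooth solution $c_E$ of the
Euler equations. The right-hand side of \eqref{conservation} is $O(\ep)$ after
integration in $t$. The energy estimate and Sobolev's inequality give
$c-c_E=O(\ep)$, with all $x$-derivatives. With \eqref{expansion} this proves (i).

For (ii), we write $\nabla_\mu T_B^{\mu\nu}=0$ in the form \eqref{abstract}, now with
$\Psi=(\theta-1,\mathbf u)\in\CC^d$ and $c=c_B:=(T_B^{0\nu})_\nu$. By \eqref{BDN},
\[
c_B=(T_0^{0\nu}(\Psi))_\nu+M^0(\Psi)\Psi_v+M^j(\Psi)\pa_j\Psi,\qquad
M^0(0)=\mathrm{diag}(na_1,a_2,\dots,a_2).
\]
Solving for $\Psi_v$ defines $\cG$. Substituting the result in $T_B^{j\nu}$ defines
$\cF^j$. Both are holomorphic functions of $(\Psi,c_B,\ep\nabla\Psi)$, and
\[
L=-\mathrm{diag}(d/a_1,d/a_2,\dots,d/a_2).
\]

We repeat section \ref{existence} with $|w|_{j,\rho}=(1+\rho)^j|w|$, placing $\Psi$ at
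level $1$ and $c_B-c_*$ at level $0$. Both levels are algebras. In place of
\eqref{linglobal} we have $\|\Psi\|_1\lesssim\|\Psi(0)\|_1+\|G\|_0$, since $L$ is
negative. The inequalities \eqref{small} hold with $\|\cdot\|_0$ in place of
$\|\cdot\|_\pa$. The only linear term that is not $O(1/\lambda)$ is $c_B-c_*$ in the
equation for $\Psi$, and we replace it by the right-hand side of its own equation. We
obtain a solution satisfying \eqref{bounds}.

Lemma \ref{slow} applies with $Y^1=Y^2=\CC^d$ and $\chi=\ep$, and gives
\[
T_B=T_0(c_B)+\ep T_{B,1}[c_B]+O(\ep^2+\ep e^{-\gamma t/\ep}).
\]
The projection $\cP_u$ annihilates variations of $T_0$ and the terms with $a_1$ and
$a_2$ in \eqref{BDN}. Thus $\cP_uT_{B,1}=-2\theta^n\sigma_E=\cP_uT_1$, by \eqref{T1}.
Both $T_{B,1}$ and $T_1$ are traceless, with vanishing $0\nu$-components. For small
$\mathbf u$, $\cP_u$ is injective on such tensors. Hence $T_{B,1}=T_1$, and $c_B$ also
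satisfies \eqref{conservation}, with $\chi=\ep$.

As in (i), $c_B-c_E=O(\ep)$, and so $c-c_B=O(\ep)$ with all $x$-derivatives. The
right-hand sides of the two copies of \eqref{conservation} therefore differ by
$O(\ep^2+\ep e^{-\gamma t/\ep})$, whose integral in $t$ is $O(\ep^2)$. The energy
estimate gives $c-c_B=O(\ep^2)$. Comparing the expansions of $T$ and $T_B$ finishes
the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{local}]
By a Poincar\'e transformation and a dilation, we may assume that the point is the
origin and that the given solution $\bar c$ equals $c_*$ there. For $r>0$,
\[
c_E(t,x)=\bar c\big(r(t-t_*/2),\,rx\big)
\]
also solves the Euler equations. Let $K$ be the ball of radius $1+t_*$. If $r$ is
small, then $c_E$ is defined on $[0,t_*]\times K$, and $\mathring c=c_E(0,\cdot)$,
$\mathring\Psi=\Psi_{\rm eq}(\mathring c)$ is a data set of size $\delta$. Theorem
\ref{main} and the energy estimate in the cone $|x|<1+t_*-t$ give
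$T=T_0(c_E)+O(\ep)$ near $(t_*/2,0)$. The factor $r$ only changes the definition of
the slow variables.
\end{proof}

\appendix
\section{Spaces of holomorphic functions.}\label{spaces}

Weights by powers of the distance to the boundary go back to Nagumo. We need the
following properties of the norms \eqref{norm}. The constants may depend on $m$ and
$p$.

\begin{lemma}\label{calculus}
Let $\rho,\tilde\rho\ge0$ and $j\in\{0,1,2\}$.
\begin{enumerate}
\item[(a)] $|w\tilde w|_{j,\rho+\tilde\rho}\lesssim
|w|_{\max(j,1),\rho}\,|\tilde w|_{j,\tilde\rho}$. For $j\le1$, the norm
$|w|_{j+1,\rho}$ is comparable to $|w'|_{j,\rho}+(1+\rho)|w|_{j,\rho}$.
\item[(b)] $|\pa_z^mw(0)|\lesssim(1+\rho)^{m-j}|w|_{j,\rho}$ and
$|z^m|_{j,\rho}\lesssim(1+\rho)^{j-m}$.
\item[(c)] If $w(0)=0$, then $|w/z|_{j,\rho}\lesssim(1+\rho)|w|_{j,\rho}$.
\item[(d)] If $w=O(z^m)$, $0\le p<m+1$ and $j\le1$, then
$|V_pw|_{j+1,\rho}\lesssim|w|_{j,\rho}$.
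\item[(e)] $|w''(z)|\lesssim(1+\rho+1/\ell(z))\,\ell(z)^{-1/2}e^{\rho|z|}\,|w|_{1,\rho}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Omega$ is convex, $\ell(sz)\ge s\ell(z)+(1-s)\ell(0)$ for $0\le s\le1$.
Integrating $w'$ along $[0,z]$ gives
\[
e^{-\rho|z|}|w(z)|\lesssim|w|_{1,\rho}.
\]
With the Leibniz rule, this proves the product estimate in (a). The comparison of
norms is immediate.

Let $r=\ell(0)/(4(1+\rho))$. On $|z|\le2r$ the weight in \eqref{norm} is comparable to
$1$. Cauchy's estimates on this disc give the first part of (b), and they give (c) for
$|z|\le r$. For $|z|\ge r$, (c) follows from $1/|z|\lesssim1+\rho$. The second part of
(b) follows from $|z|^le^{-\rho|z|}\lesssim(1+\rho)^{-l}$.

For (d), put $R=(1+\rho)|z|$. The Schwarz lemma on $|z|\le2r$ and the bound
$\ell(sz)\gtrsim\ell(z)$ give
\[
|w(sz)|\lesssim\min(1,sR)^m\,e^{sR}\,\ell(z)^{-1/2}\,|w|_{0,\rho}.
\]
Since
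\[
R^p\int_0^Rs^{-p}\min(1,s)^me^s\,\dd s\lesssim e^R\lesssim e^{\rho|z|},
\]
we obtain $(1+\rho)|V_pw|_{0,\rho}\lesssim|w|_{0,\rho}$. Now use
$(V_pw)'=w+pV_pw/z$ and (c), first for $j=0$ and then for $j=1$.

Finally, (e) is Cauchy's estimate for $w'$ on the disc centered at $z$ of radius
$\min(\ell(z)/2,\,1/(1+\rho))$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BRSSS} R. Baier, P. Romatschke, D. T. Son, A. O. Starinets and M. A. Stephanov,
\emph{Relativistic viscous hydrodynamics, conformal invariance, and holography},
JHEP 04 (2008), 100.

\bibitem{BDN} F. S. Bemfica, M. M. Disconzi and J. Noronha, \emph{Causality and
existence of solutions of relativistic viscous fluid dynamics with gravity},
Phys. Rev. D 98 (2018), 104064.

\bibitem{BDN2} F. S. Bemfica, M. M. Disconzi and J. Noronha, \emph{First-order
general-relativistic viscous fluid dynamics}, Phys. Rev. X 12 (2022), 021044.

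\bibitem{BDRS} F. S. Bemfica, M. M. Disconzi, C. Rodriguez and Y. Shao, \emph{Local
well-posedness in Sobolev spaces for first-order conformal causal relativistic
viscous hydrodynamics}, arXiv:1911.02504.

\bibitem{BHMR} S. Bhattacharyya, V. E. Hubeny, S. Minwalla and M. Rangamani,
\emph{Nonlinear fluid dynamics from gravity}, JHEP 02 (2008), 045.

\bibitem{CY} P. M. Chesler and L. G. Yaffe, \emph{Numerical solution of gravitational
dynamics in asymptotically anti-de Sitter spacetimes}, JHEP 07 (2014), 086.

\bibitem{CL} L. Ciambelli and L. Lehner, \emph{Fluid-gravity correspondence and causal
first-order relativistic viscous hydrodynamics}, Phys. Rev. D 108 (2023), 126019.

\bibitem{CSBDN} I. Cordeiro, E. Speranza, F. S. Bemfica, M. M. Disconzi and J. Noronha,
\emph{Nonlinear causality and strong hyperbolicity of Einstein-Israel-Stewart theories
of transient relativistic fluid dynamics}, arXiv:2607.05639.

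\bibitem{Da} T. Damour, \emph{Surface effects in black hole physics}, Proceedings of
the Second Marcel Grossmann Meeting, North-Holland, 1982.

\bibitem{dHSS} S. de Haro, K. Skenderis and S. N. Solodukhin, \emph{Holographic
reconstruction of spacetime and renormalization in the AdS/CFT correspondence},
Comm. Math. Phys. 217 (2001), 595--622.

\bibitem{Di} M. M. Disconzi, \emph{On the well-posedness of relativistic viscous
fluids}, Nonlinearity 27 (2014), 1915--1935.

\bibitem{DR} J. Duchon and R. Robert, \emph{Global vortex sheet solutions of Euler
equations in the plane}, J. Differential Equations 73 (1988), 215--224.

\bibitem{DW} J. Dunn and C. Warnick, \emph{Stability of the toroidal AdS Schwarzschild
solution in the Einstein-Klein-Gordon system}, arXiv:1807.04986.

\bibitem{EK} A. Enciso and N. Kamran, \emph{Lorentzian Einstein metrics with prescribed
conformal infinity}, J. Differential Geom. 112 (2019), 505--554.

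\bibitem{Fr} H. Friedrich, \emph{Einstein equations and conformal structure: existence
of anti-de Sitter-type space-times}, J. Geom. Phys. 17 (1995), 125--184.

\bibitem{GHZ} T. Giannakopoulos, D. Hilditch and M. Zilh\~ao, \emph{Hyperbolicity of
general relativity in Bondi-like gauges}, Phys. Rev. D 102 (2020), 064035.

\bibitem{GJ} E. Gourgoulhon and J. L. Jaramillo, \emph{A 3+1 perspective on null
hypersurfaces and isolated horizons}, Phys. Rep. 423 (2006), 159--294.

\bibitem{HY} M. Haack and A. Yarom, \emph{Nonlinear viscous hydrodynamics in various
dimensions using AdS/CFT}, JHEP 10 (2008), 063.

\bibitem{HJW} M. P. Heller, R. A. Janik and P. Witaszczyk, \emph{Hydrodynamic gradient
expansion in gauge theory plasmas}, Phys. Rev. Lett. 110 (2013), 211602.

\bibitem{HL} W. A. Hiscock and L. Lindblom, \emph{Generic instabilities in first-order
dissipative relativistic fluid theories}, Phys. Rev. D 31 (1985), 725--733.

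\bibitem{HH} G. T. Horowitz and V. E. Hubeny, \emph{Quasinormal modes of AdS black holes
and the approach to thermal equilibrium}, Phys. Rev. D 62 (2000), 024027.

\bibitem{HK} R. E. Hoult and P. Kovtun, \emph{Causal first-order hydrodynamics from
kinetic theory and holography}, Phys. Rev. D 106 (2022), 066023.

\bibitem{IS} W. Israel and J. M. Stewart, \emph{Transient relativistic thermodynamics
and kinetic theory}, Ann. Physics 118 (1979), 341--372.

\bibitem{Ki} S. Kichenassamy, \emph{On a conjecture of Fefferman and Graham},
Adv. Math. 184 (2004), 268--288.

\bibitem{Ko} P. Kovtun, \emph{First-order relativistic hydrodynamics is stable},
JHEP 10 (2019), 034.

\bibitem{MW} T. M\"adler and J. Winicour, \emph{Bondi-Sachs formalism},
Scholarpedia 11 (2016), 33528.

\bibitem{Ni} T. Nishida, \emph{Fluid dynamical limit of the nonlinear Boltzmann equation
to the level of the compressible Euler equation}, Comm. Math. Phys. 61 (1978),
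119--148.

\bibitem{Pa} T. Patel, H. V. Hirvonen, F. S. Bemfica, M. M. Disconzi, J. Noronha and
J.-F. Paquet, \emph{Mathematical foundations and numerical simulations of BDNK
hydrodynamics: from heavy-ion collisions to astrophysics}, arXiv:2611.09582.

\bibitem{PSS} G. Policastro, D. T. Son and A. O. Starinets, \emph{Shear viscosity of
strongly coupled $N=4$ supersymmetric Yang-Mills plasma}, Phys. Rev. Lett. 87 (2001),
081601.

\bibitem{Wa} C. M. Warnick, \emph{On quasinormal modes of asymptotically anti-de Sitter
black holes}, Comm. Math. Phys. 333 (2015), 959--1035.

\end{thebibliography}

\end{document}
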